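\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Singular minimizers in transmission problems]{Singular variational solutions of free transmission problems in dimension six}
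\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of the Bernoulli type free transmission functional
$$
J(v):=\int \langle A_+\nabla v^+,\nabla v^+\rangle+\langle A_-\nabla v^-,\nabla v^-\rangle+\lambda_+\chi_{\{v>0\}}+\lambda_-\chi_{\{v\le0\}},
$$
where $A_\pm$ are constant positive definite matrices. If $A_\pm$ are multiples of the identity, every sign-changing minimizing cone is flat, and singular one-phase minimizing cones first occur in dimension seven. We prove that for general matrices there are singular two-phase minimizing cones already in dimension six. The cones are explicit. Each of their phases is an unstable solution of the one-phase problem, and the phases are placed so that each stabilizes the other. We also show that in dimension three there are no two-phase cones with an isolated singularity, for any pair of matrices.
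\end{abstract}

\maketitle

\noindent\textbf{2020 Mathematics Subject Classification:} 35R35, 35B65, 35J20.

\tableofcontents

\section{Introduction}

Transmission problems describe bodies whose constitutive law jumps across an interface. In a \emph{free} transmission problem the jump takes place where the solution crosses a threshold, as it does when a solid melts, so that the interface is one of the unknowns. Amaral and Teixeira \cite{AT15} studied the variational model
\begin{equation}\label{model}
\int \langle A(x,v)\nabla v,\nabla v\rangle+f(x,v)v+Q(x)\lambda(v)\,dx,
\qquad \lambda(v):=\lambda_+\chi_{\{v>0\}}+\lambda_-\chi_{\{v\le 0\}},
\end{equation}
in which $A(x,v)=A_\pm(x)$ according to the sign of $v$. They proved H\"older estimates that improve as the jump becomes small. Moreira and Shrivastava \cite{MS22} removed the smallness assumption when $A_\pm$ are continuous \emph{scalar} functions. Their tool is the map $\mathcal T_{a,b}(v)=av^+-bv^-$. Once the coefficients are frozen, it turns \eqref{model} into the functional of Alt, Caffarelli and Friedman \cite{ACF84}.

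Crystals and composites conduct anisotropically, and no such reduction exists when $A_+$ and $A_-$ are not proportional. It is then natural to ask whether the classical regularity theory is still true for minimizers. We consider this question for the frozen functional
\begin{equation}\label{J}
J(v;D):=\int_D \langle A_+\nabla v^+,\nabla v^+\rangle+\langle A_-\nabla v^-,\nabla v^-\rangle+\lambda(v),\qquad D\subset\R^N,
\end{equation}
under the following assumptions.
\begin{enumerate}[label=\textbf{(G\arabic*)}]
\item\label{G1} (\textbf{Ellipticity}) $A_\pm$ are constant, symmetric and positive definite.
\item\label{G2} $\Lambda:=\lambda_+-\lambda_-\ge0$.
\end{enumerate}

In the scalar case, the description of the free boundary rests on two facts. First, by the monotonicity formula of \cite{ACF84}, a blow-up in which both phases are present is flat, in every dimension. Such points are regular by Caffarelli's theorems \cite{C87,C89}. Second, the remaining blow-ups are minimizing cones of the one-phase problem of Alt and Caffarelli \cite{AC81}. These are flat for $N\le4$ by \cite{CJK04,JS15} and for $N\le6$ by the recent preprint \cite{OAI26}, whereas De Silva and Jerison \cite{DJ09} found a singular one for $N=7$.

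Less is known for two unrelated matrices. In the plane, Caffarelli, De Silva and Savin \cite{CDS18} proved that solutions are Lipschitz and that two-phase blow-ups are flat. They also observed that for $N\ge3$ this cannot hold for all the free boundary conditions that they allow. Soave and Terracini \cite{ST23} showed that the monotonicity formula holds in general only with a smaller exponent. For the equation $\dive(A_+\nabla u^+-A_-\nabla u^-)=0$, Andersson and Mikayelyan \cite{AM13} proved partial regularity of the interface, and Fern\'andez-Real \cite{FR26} constructed non-Lipschitz solutions in $\R^4$. These counterexamples do not address minimality, which is a severe restriction: singular one-phase solutions exist from dimension three on, but they do not minimize below dimension seven. Since each phase of \eqref{J} is governed by the Laplacian after a linear change of variables, one could expect seven to be the threshold for \eqref{J} too.

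We show that it is not. \emph{In $\R^6$ the functional \eqref{J} has minimizers whose free boundary is singular at a point where both phases grow linearly} (Theorem \ref{main}). Thus both of the facts above fail for anisotropic media. That anisotropy can lower a critical dimension is known for minimal surfaces \cite{M91}. The difference here is that the anisotropy of each phase alone can be removed, and only the mismatch between the two is responsible. In the opposite direction, we prove that no cone of this kind exists in $\R^3$ (Theorem \ref{three}).

The proof of Theorem \ref{main} has two parts. The first is algebraic. Among the Lawson type one-phase cones studied by Hong \cite{H15} (see also \cite{FTW26}) there is one in $\R^3\times\R^3$ whose positivity set is $\Omega=\{3|X|^2>|Y|^2\}$. The complement of $\Omega$ is a linear image of $\Omega$, so it can be filled by a second copy of the same solution. Placing two copies of one profile in complementary quadratic cones is also the device of \cite{FR26}. The symmetric placement is unstable in dimension six. However, the gradient of our profile has constant length on the free boundary. Therefore the second copy may be moved by any element of $O(3,3)$, and we move it by a large Lorentz boost.

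The second part shows that this twist makes the pair minimizing. We prove an inequality for a single phase (Proposition \ref{key}). It says that moving the free boundary can save energy only up to $\frac4{15}$ times an explicit weight, and that near a three-dimensional subspace contained in $\partial\Omega$ it costs at least $\frac3{10}$ times a second weight. The twist exchanges the two weights. Hence whatever one phase can save, the other has to pay with interest. The inequality is proved by sliding dilations of a subsolution and a supersolution, a method that goes back to \cite{BDG69,DJ09}. Our barriers are explicit and no numerical computation is needed.

We do not decide whether singular minimizers exist in dimensions four and five. Our examples are Lipschitz continuous, so they also do not settle whether all minimizers are Lipschitz in low dimensions.

\medskip
\textbf{Outline of the paper:} Section \ref{results} contains the statements. In Section \ref{tool} we introduce the one-phase cone and the twist, and we state the one-phase inequality. Section \ref{sliding} reduces this inequality to the existence of two barriers, which are built in Sections \ref{symmetric} and \ref{null}. Theorem \ref{three} is proved in Section \ref{dim3} and Theorem \ref{main} in Section \ref{final}.

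\section{Main definitions and results}\label{results}

\begin{definition}
A function $u\in H^1(D)$ is an absolute minimizer of $J(\cdot;D)$ if $J(u;D)\le J(v;D)$ whenever $v-u\in H^1_0(D)$.
\end{definition}

\begin{definition}\label{cone}
A two-phase cone is a continuous, sign-changing function $u$ on $\R^N$, positively homogeneous of degree one, with the following properties. The set $\{u=0\}\setminus\{0\}$ is a real analytic hypersurface with one phase on each side, $\dive(A_\pm\nabla u^\pm)=0$ in $\{u^\pm>0\}$, and
\begin{equation}\label{fbc}
\langle A_+\nabla u^+,\nabla u^+\rangle-\langle A_-\nabla u^-,\nabla u^-\rangle=\Lambda\qquad\text{on }\{u=0\}\setminus\{0\}.
\end{equation}
The cone is flat if $\{u=0\}$ is a hyperplane, and singular otherwise.
\end{definition}

Write the points of $\R^6$ as $(x,y)\in\R^3\times\R^3$. For $K\ge3$ let
\begin{equation}\label{matrices}
A_+:=\diag(K,K,K,1,1,1),\qquad A_-:=\diag(1,1,1,K,K,K),
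\end{equation}
and set
$$
\tau:=\sqrt{\frac{(K-3)(3K-1)}{K}},\qquad \beta:=\sqrt{\frac{K(K-3)}{3K-1}},\qquad c_K:=\sqrt{\frac{K}{3(K-1)(3K-1)}}.
$$
Given slopes $m_\pm>0$, we define $p(x,y):=|x|^2-|y|^2+\tau\,x\cdot y$ and
\begin{equation}\label{u}
u(x,y):=c_K\Big(m_+\frac{p^+(x,y)}{|x+\beta y|}-m_-\frac{p^-(x,y)}{|y-\beta x|}\Big).
\end{equation}
Each fraction is understood to be zero where its numerator vanishes.

\medskip
\noindent\textbf{Main results:}

\begin{theorem}[A singular two-phase minimizer in $\R^6$]\label{main}
There is $K_0$ such that the following holds for all $K\ge K_0$ and $\Lambda\ge0$. Let $A_\pm$ be given by \eqref{matrices}, and suppose that
$$
m_+^2-m_-^2=\Lambda,\qquad m_-^2>8\Lambda.
$$
Then the function $u$ in \eqref{u} is a singular two-phase cone. In every bounded open set $D\subset\R^6$ it is the unique absolute minimizer of $J(\cdot;D)$ with its own boundary values. More precisely, there is $c(K)>0$ such that, whenever $v-u\in H^1_0(D)$,
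\begin{equation}\label{quant}
J(v;D)-J(u;D)\ge c(K)\,(m_-^2-8\Lambda)\int_{D\cap\{uv\le0\}}\frac{|p(x,y)|}{|x|^2+|y|^2}\,dx\,dy.
\end{equation}
\end{theorem}

\begin{corollary}\label{cyl}
For every $N\ge6$ and $\Lambda\ge0$ there are matrices satisfying \ref{G1} and an absolute minimizer of $J(\cdot;B_1)$ whose free boundary has a singular set of dimension $N-6$. Both phases grow linearly at every singular point.
\end{corollary}

\begin{theorem}[Two-phase cones in $\R^3$]\label{three}
If $N=3$, then under \ref{G1}--\ref{G2} every two-phase cone is flat.
\end{theorem}

\begin{remark}
The first dimension in which a singular two-phase cone can be a minimizer is therefore $4$, $5$ or $6$. Theorem \ref{three} is not by itself a regularity theorem, because we do not know that blow-ups of minimizers of \eqref{J} are homogeneous.
\end{remark}

\begin{remark}
The matrices \eqref{matrices} are invariant under $O(3)\times O(3)$, but $u$ is not. The functions $u(x,Oy)$ with $O\in O(3)$ form a three-parameter family of singular minimizing cones of one and the same functional.
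\end{remark}

\section{Preliminary tool: a one-phase cone and its twisted copy}\label{tool}

We use a second copy of $\R^6$, with points $z=(X,Y)$, and we write $s=|X|$, $t=|Y|$, $r=|z|$. For a function $f(s,t)$ we have
\begin{equation}\label{reduce}
\Delta_{\R^6}\frac{f}{st}=\frac{f_{ss}+f_{tt}}{st}.
\end{equation}
Let
$$
P:=3s^2-t^2,\qquad \Omega:=\{P>0\},\qquad U:=\frac{P}{4\sqrt3\,s}=\frac{\operatorname{Im}(s+it)^3}{4\sqrt3\,st}\quad(s>0).
$$
By \eqref{reduce}, $U$ is harmonic in $\{s>0\}$, and a direct computation gives
\begin{equation}\label{gradU}
|\nabla U|^2=1-\frac{P}{3s^2}+\frac{P^2}{48s^4}.
\end{equation}
Hence $U^+$, extended by zero outside $\Omega$, is a Lipschitz solution of the one-phase problem associated with
$$
\FF(v;D):=\int_D|\nabla v|^2+\chi_{\{v>0\}}.
$$

\begin{remark}
$U^+$ does not minimize $\FF$. Indeed, $\arctan(t/s)/(st)$ is positive and harmonic in $\Omega$, and it has the critical homogeneity $-2$. On $\partial\Omega\cap\{r=1\}$ its outer logarithmic derivative is $\frac3\pi+\frac2{\sqrt3}$, which is less than the mean curvature $\frac4{\sqrt3}$. So $U^+$ is unstable by the criterion of \cite{CJK04}. We shall not use this fact.
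\end{remark}

In the null coordinates $\xi:=\sqrt3X+Y$ and $\eta:=\sqrt3X-Y$ we have $P=\xi\cdot\eta$. For $\delta>0$ we introduce the weight
$$
q_\delta:=\frac{4\delta|P|}{\delta^2|\xi|^2+|\eta|^2+2\delta|P|}\in[0,1].
$$
It is homogeneous of degree zero and continuous away from the origin. We note that
\begin{equation}\label{qs}
q_1=\frac{P}{3s^2}\ \text{ if }P>0,\qquad q_1=\frac{|P|}{t^2}\ \text{ if }P<0,\qquad
q_\delta\le\frac{4\delta|P|}{|\eta|^2}\le\frac{16\,\delta r^2}{|P|}\ \text{ if }P\neq0 .
\end{equation}

\begin{lemma}[The twist]\label{twist}
Let $K\ge3$ and $S(x,y):=(y,-x)$. There are a linear isomorphism $T_+:(x,y)\mapsto(X,Y)$ and a number $0<\delta\le4/K$ such that, with $T_-:=T_+\circ S$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\langle A_\pm\nabla(f\circ T_\pm),\nabla(f\circ T_\pm)\rangle=|\nabla f|^2\circ T_\pm$ for every $f\in H^1_{loc}(\R^6)$;
\item $P\circ T_\pm=\pm\frac{2}{K-1}\,p$, and the function \eqref{u} satisfies $u^\pm=m_\pm\,U^+\circ T_\pm$;
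\item $q_1\circ T_-=q_\delta\circ T_+$ and $q_\delta\circ T_-=q_1\circ T_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\vartheta\in[0,\pi/6)$ with $\cos2\vartheta=\frac{K+1}{2(K-1)}$, and define $T_+$ by
$$
X=\cos\vartheta\,\frac{x}{\sqrt K}+\sin\vartheta\,y,\qquad Y=-\sin\vartheta\,\frac{x}{\sqrt K}+\cos\vartheta\,y.
$$
This is the map $(x,y)\mapsto(x/\sqrt K,y)$ followed by a rotation. Since $S$ exchanges $A_+$ and $A_-$, we get (a). Next,
$$
P\circ T_+=\frac{1+2\cos2\vartheta}{K}|x|^2+\frac{4\sin2\vartheta}{\sqrt K}\,x\cdot y+(1-2\cos2\vartheta)|y|^2=\frac{2}{K-1}\,p.
$$
Also $X=K^{-1/2}\cos\vartheta\,(x+\beta y)$ and $\cos^2\vartheta=\frac{3K-1}{4(K-1)}$, so that $U\circ T_+=c_K\,p/|x+\beta y|$. As $p\circ S=-p$, this proves (b).

The choice of $\vartheta$ says that $K=\cot(\frac\pi6+\vartheta)\cot(\frac\pi6-\vartheta)$. Therefore, with $\gamma:=\sqrt K\tan(\frac\pi6-\vartheta)$,
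$$
\xi\circ T_+=C_1(y+\gamma x),\qquad \eta\circ T_+=C_2(x-\gamma y),
$$
where $C_1=2\sin(\frac\pi6+\vartheta)\ge1$ and $C_2=2K^{-1/2}\cos(\frac\pi6-\vartheta)$. Set $\delta:=(C_2/C_1)^2\le4/K$. Then
$$
\xi\circ T_-=-\delta^{-1/2}\,\eta\circ T_+,\qquad \eta\circ T_-=\delta^{1/2}\,\xi\circ T_+ ,
$$
and (c) follows from the definition of the weights.
\end{proof}

The analytic content of the paper is the next statement. Its proof occupies Sections \ref{sliding}--\ref{null}.

\begin{proposition}[Key inequality for one phase]\label{key}
There is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. If $D\subset\R^6$ is bounded and open, $v\ge0$ and $v-U^+\in H^1_0(D)$, then
\begin{equation}\label{keyineq}
\FF(v;D)-\FF(U^+;D)\ge\int_{D\cap(\{v>0\}\triangle\Omega)}\Big(\frac3{10}\,q_\delta-\frac4{15}\,q_1\Big).
\end{equation}
\end{proposition}

\section{Minimality via barriers}\label{sliding}

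Let
$$
g:=1+\sgn(P)\Big(\frac3{10}\,q_\delta-\frac4{15}\,q_1\Big),\qquad \FF_g(v;D):=\int_D|\nabla v|^2+g\,\chi_{\{v>0\}}.
$$
The weight $g$ is positive, bounded, homogeneous of degree zero and continuous away from the origin. Inequality \eqref{keyineq} is the same as $\FF_g(v;D)\ge\FF_g(U^+;D)$.

\begin{definition}\label{barriers}
A pair of barriers consists of open sets $\OO_-=\Omega$ and $\OO_+\supset\overline\Omega$, and of functions $w_\pm\in C^2(\OO_\pm)$, such that:
\begin{enumerate}[label=\textbf{\textup{(B\arabic*)}}]
\item\label{B1} the sets $\{w_\pm\ge0\}$ are closed in $\R^6$;
\item\label{B2} $\pm\Delta w_\pm\le0$ in $\OO_\pm$;
\item\label{B3} $\pm(g-|\nabla w_\pm|^2)>0$ on $\{w_\pm=0\}$;
\item\label{B4} $w_-\le U\le w_+$ in $\Omega$, $w_+>0$ on $\overline\Omega$, and $\rho\,\widehat w_\pm(z/\rho)\to U^+(z)$ for a.e.\ $z$ as $\rho\to0$.
\end{enumerate}
Here $\widehat w_\pm$ is the positive part of $w_\pm$, extended by zero to $\R^6$. It is locally Lipschitz by \ref{B1}.
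\end{definition}

\begin{lemma}\label{slide}
If a pair of barriers exists for some $\delta$, then \eqref{keyineq} holds for this $\delta$.
\end{lemma}

\begin{proof}
Extending competitors by $U^+$, we may assume that $D$ is a ball. By the direct method, $\FF_g(\cdot;D)$ has a minimizer $v$ among the nonnegative functions in $U^+ +H^1_0(D)$. By truncation, $v$ is bounded. It is enough to show that $v=U^+$. Given one of the two barriers $w$, we write $w_\rho(z):=\rho\,w(z/\rho)$, and similarly for $\widehat w_\rho$. These dilations also satisfy \ref{B1}--\ref{B4}.

\medskip
\noindent\textbf{Upper bound.} Take $w=w_+$ and let $I:=\{\rho>0: v\le\widehat w_\rho\text{ a.e.\ in }D\}$. This set is closed in $(0,\infty)$. It contains all large $\rho$, because $w(0)>0$. We claim that it is open.

Let $\rho_*\in I$. Then $v=0$ a.e.\ outside the compact set $E:=\{w_{\rho_*}\ge0\}\cap\overline D$. For $\rho$ close to $\rho_*$, the function $w_\rho$ is defined near $E$. By \ref{B3} and compactness, it satisfies $|\nabla w_\rho|^2<g$ on $E\cap\{w_\rho\le0\}$. The function $f:=(v-\widehat w_\rho)^+$ lies in $H^1_0(D)$ and vanishes outside $E$, so \ref{B2} gives $\int\nabla w_\rho\cdot\nabla f\ge0$. By minimality,
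\begin{align*}
0\ge\FF_g(v;D)-\FF_g(v-f;D)
&=\int_{\{f>0,\,w_\rho>0\}}\big(|\nabla f|^2+2\nabla w_\rho\cdot\nabla f\big)+\int_{\{f>0,\,w_\rho\le0\}}\big(|\nabla f|^2+g\big)\\
&\ge\int_{\{f>0,\,w_\rho>0\}}|\nabla f|^2+\int_{\{f>0,\,w_\rho\le0\}}\big(|\nabla f-\nabla w_\rho|^2+g-|\nabla w_\rho|^2\big).
\end{align*}
The last integrand is positive. Hence $\nabla f=0$ a.e., so $f=0$ and $\rho\in I$. We conclude that $I=(0,\infty)$. Letting $\rho\to0$ gives $v\le U^+$.

\medskip
\noindent\textbf{Lower bound.} Take $w=w_-$ and $I:=\{\rho>0: v\ge\widehat w_\rho\text{ a.e.\ in }D\}$. This set is closed. It contains all large $\rho$, because $\widehat w$ vanishes near the origin by \ref{B1}.

Let $\rho_*\in I$. For $\rho$ close to $\rho_*$, the set $\{\widehat w_\rho>0\}\cap\{\widehat w_{\rho_*}=0\}\cap\overline D$ lies in a small neighbourhood of $\{w_{\rho_*}=0\}\cap\overline D$. Thus $|\nabla w_\rho|^2>g$ on it. The function $f:=(\widehat w_\rho-v)^+$ lies in $H^1_0(D)$, and $\{f>0,\,v=0\}$ is contained in that set up to a null set. Since $\int\nabla w_\rho\cdot\nabla f\le0$,
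$$
0\ge\FF_g(v;D)-\FF_g(v+f;D)\ge\int_{\{f>0,\,v>0\}}|\nabla f|^2+\int_{\{f>0,\,v=0\}}\big(|\nabla w_\rho|^2-g\big).
$$
Again $f=0$. So $I=(0,\infty)$, and $v\ge U^+$.
\end{proof}

On the zero set of a barrier $w_\pm$ we have $\mp P>0$. Consequently \ref{B3} can be written as
\begin{equation}\label{B3'}
\GG[w_\pm]:=\pm\big(1-|\nabla w_\pm|^2\big)+\frac4{15}\,q_1>\frac3{10}\,q_\delta\qquad\text{on }\{w_\pm=0\}.
\end{equation}

\section{Rotationally symmetric barriers}\label{symmetric}

In this section we deal with \eqref{B3'} without its right hand side. Set
$$
G_-:=\Omega,\qquad G_+:=\R^6\setminus\{s=0,\ t\ge1\}.
$$
Let $\zeta:=s+it$, and let $\omega=\sigma+i\varrho$ be the square root of $1+\zeta^2$ in the closed first quadrant. We define
$$
W_-:=\frac{P-\frac38r^{-2}}{4\sqrt3\,s}\quad\text{in }G_-,\qquad\quad
W_+:=\frac{3\sigma^2-\varrho^2-\frac32}{4\sqrt3\,\sigma}\quad\text{in }G_+.
$$

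\begin{lemma}\label{W}
The functions $W_\pm$ are smooth and harmonic in $G_\pm$, and they have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The sets $\{W_-\ge0\}$ and $\{W_+\ge-L\}$, $L\ge0$, are closed in $\R^6$.
\item On $\{W_\pm=0\}$ we have $\mp P>0$ and $\pm(1-|\nabla W_\pm|^2)\ge-\frac14q_1$.
\item In $G_\pm\cap\{t\le2s\}$, as $r\to\infty$,
$$
\pm(W_\pm-U)=\frac{\sqrt3}{32\,sr^2}+O(r^{-5}),
$$
and the gradient of the remainder is $O(r^{-6})$.
\item $W_-\le U\le W_+$ in $\Omega$, and $W_+>0$ on $\overline\Omega$. Moreover, $\rho W_\pm(z/\rho)\to U(z)$ as $\rho\to0$ for $z\in G_\pm\cap\{s>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2\sigma^2=|1+\zeta^2|+1+s^2-t^2$ and $\varrho^2=\sigma^2-1-s^2+t^2$, and $|1+\zeta^2|^2$ is a polynomial in $z$. So $\sigma$ is continuous on $\R^6$ and positive exactly on $G_+$, and $W_+$ is smooth there. Since $W_+\to-\infty$ as $\sigma\to0$, and $\{W_-\ge0\}=\{Pr^2\ge\frac38\}$, we get (a). As $\sigma\varrho=st$,
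$$
4\sqrt3\,st\,W_-=\operatorname{Im}\big(\zeta^3+\tfrac38\zeta^{-1}\big),\qquad
4\sqrt3\,st\,W_+=\operatorname{Im}F,\qquad F(\zeta):=\omega^3-\tfrac32\omega.
$$
Harmonicity follows from \eqref{reduce}. The Laurent series $F=\zeta^3-\frac38\zeta^{-1}+O(\zeta^{-3})$ has real coefficients, and this gives (c).

We turn to (b). On $\{W_-=0\}$ we have $P=\frac38r^{-2}>0$, and $z\cdot\nabla P=2P$ gives
$$
48s^2|\nabla W_-|^2=\Big|\nabla P+\frac{2P}{r^2}z\Big|^2\ge|\nabla P|^2=48s^2-4P.
$$
By \eqref{qs}, this is the claim for $W_-$.

On $\{W_+=0\}$ we have $\varrho^2=3\sigma^2-\frac32$. Put $M:=|\omega|^2=4\sigma^2-\frac32$. Then
$$
2(t^2-s^2)=M+\tfrac12,\qquad r^4=(t^2-s^2)^2+4\sigma^2\varrho^2=(M+\tfrac12)^2-\tfrac34 .
$$
It follows that $P=r^2-(M+\frac12)<0$, and that
\begin{equation}\label{aux}
\tfrac34=|P|\,(r^2+M+\tfrac12)\le(2M+1)|P|,\qquad 4t^2=2r^2+M+\tfrac12\le3(M+\tfrac12).
\end{equation}
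On the same set $F'=(3\omega^2-\frac32)\zeta/\omega=(-2\varrho^2+6i\sigma\varrho)\zeta/\omega$. Therefore, first where $\varrho>0$ and then everywhere by continuity,
$$
|\nabla W_+|^2=\frac{|F'|^2}{48\sigma^2\varrho^2}=\frac{(M+1)\,r^2}{M(M+\frac32)}=1+\frac{\frac12-(M+1)|P|}{M(M+\frac32)}.
$$
By \eqref{aux}, the last numerator is at most $\frac13(M-1)|P|$. Thus
$$
|\nabla W_+|^2-1\le\frac{|P|}{3(M+\frac32)}\le\frac{|P|}{4t^2}=\frac14q_1 .
$$

Finally, $W_+(0)>0$, and by (b) $W_+$ does not vanish on the connected set $\overline\Omega$. So $W_+>0$ there. The harmonic function $W_+-U$ is positive on $\partial\Omega$ and tends to zero at infinity by (c). Hence it is nonnegative in $\Omega$. The convergence in (d) follows from
\begin{equation}\label{close}
|\omega-\zeta|=|\omega+\zeta|^{-1}\le r^{-1}. \qedhere
\end{equation}
\end{proof}

We now create some room in the interior inequality. In $\R^6$,
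\begin{equation}\label{room}
\Delta(1+r^2)^{-3/2}\le-3(1+r^2)^{-5/2}.
\end{equation}
For $\theta>0$ let
$$
V_\pm:=W_\pm\pm\theta(1+r^2)^{-3/2},\qquad h:=\pm(V_\pm-U).
$$
The function $h$ depends on the choice of sign. From now on $c$ and $C$ denote positive absolute constants, as do the constants implicit in $O(\cdot)$.

\begin{lemma}\label{V}
There are absolute constants $R_0\ge1$ and $\theta\in(0,1)$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $\{V_\pm=0\}\cap\{r\le R_0\}$ we have $\GG[V_\pm]\ge c$ and $|P|\ge c$.
\item In $G_\pm\cap\{t\le2s,\ r\ge R_0\}$ we have $cr^{-3}\le h\le Cr^{-3}$ and $|\nabla h|\le Cr^{-4}$.
\item Let $z\in G_\pm$ with $r\ge R_0$, and suppose that $\varphi:=\mp V_\pm(z)\in[0,1]$. Then at $z$
$$
t\le2s,\qquad \mp U=h+\varphi,\qquad \GG[V_\pm]\ge cr^{-4}-C\varphi/r.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) follows from Lemma \ref{W}(c). In (c), the bound $t\le2s$ is trivial for the lower sign. For the upper sign, $W_+(z)\ge-2$ gives $\varrho^2\le3\sigma^2+8\sqrt3\,\sigma$. By \eqref{close}, this implies $t\le2s$ for large $r$.

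Put $\ell:=\mp U=h+\varphi$. For large $r$ we have $0<\ell\le2$, so that $P=O(r)$ and $s=\frac r2+O(1)$. From \eqref{gradU} and \eqref{qs},
$$
q_1=\frac{8\ell}{\sqrt3\,r}\big(1+O(r^{-1})\big),\qquad \pm(1-|\nabla U|^2)=-\frac{8\ell}{\sqrt3\,r}\big(1+O(r^{-1})\big).
$$
Moreover, $\nabla U\cdot\nabla s=\frac{\sqrt3}2+O(r^{-1})$ and $\nabla U\cdot\nabla r=U/r=O(r^{-1})$. By Lemma \ref{W}(c),
$$
-2\nabla U\cdot\nabla h\mp|\nabla h|^2=\frac{6h}{\sqrt3\,r}\big(1+O(r^{-1}+\theta)\big).
$$
Adding these expansions, we obtain
$$
\sqrt3\,r\,\GG[V_\pm]\ge\Big(6-8\cdot\frac{11}{15}-C(r^{-1}+\theta)\Big)h-C\varphi.
$$
Since $6-\frac{88}{15}>0$, part (c) holds for a large $R_0$ and all small $\theta$. We fix this $R_0$.

On the compact set $\{W_\pm=0\}\cap\{r\le R_0\}$ we have $P\ne0$ and $\GG[W_\pm]\ge\frac1{60}q_1>0$, by Lemma \ref{W}(b). By Lemma \ref{W}(a), as $\theta\to0$ the zeros of $V_\pm$ in $\{r\le R_0\}$ can accumulate only on this set. So (a) holds once $\theta$ is small enough.
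\end{proof}

\section{Barriers near a null plane and proof of Proposition \ref{key}}\label{null}

We use the orthonormal coordinates
$$
a:=\tfrac12(X+\sqrt3\,Y),\qquad b:=\tfrac12(\sqrt3X-Y).
$$
In these coordinates
\begin{equation}\label{ab}
\xi=\sqrt3\,a+b,\qquad\eta=2b,\qquad 2s=|a+\sqrt3\,b|,\qquad U=\frac{b\cdot(a+b/\sqrt3)}{|a+\sqrt3\,b|}.
\end{equation}
For small $\delta$, the weight $q_\delta$ is concentrated near the subspace $\{b=0\}$, which lies in $\partial\Omega$. This subspace has codimension three, so it carries a Newtonian potential that decays like $|b|^{-1}$. We shall correct $V_\pm$ by such a potential, with its singularity pushed slightly out of $\Omega$.

\subsection{The correction}
We first fix a small absolute constant $\eps>0$. Next we take $r_1\ge R_0$ large depending on $\eps$, and we let
$$
0<\delta\le\delta_0:=r_1^{-17}.
$$
The constants $c,C$ do not depend on these parameters. We write $o(1)$ for quantities that, for fixed $\eps$, tend to zero as $r_1\to\infty$, uniformly in $z$ and $\delta$.

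For $r\ge r_1$ define
$$
d_0:=\frac{\sqrt3}2\,\delta r,\qquad H:=\eps^{-2}r^{-3},\qquad
d:=\begin{cases}d_0&\text{for the sign }-,\\[2pt] d_0+\frac92H&\text{for the sign }+.\end{cases}
$$
Thus $d/r=o(1)$. Set
$$
n:=\frac ar,\qquad \tilde b:=b+dn,\qquad R:=|\tilde b|,\qquad \mu:=\frac{\tilde b\cdot n}{R}\in[-1,1],\qquad k:=\frac dR,
$$
and consider the closed tubes
$$
\NN:=\{r\ge r_1,\ R\le d/2\}\ \subset\ \ZZ:=\{r\ge r_1,\ R\le\eps^2r\}.
$$
Fix a smooth function $\chi_0:\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and let $\chi:=\chi_0(\log r/\log r_1)$. Outside $\NN$ we define
$$
\Phi:=H\,k^{\alpha}\,(1-\eps\mu),\qquad \alpha:=1-4\eps,\qquad \phi:=\chi^2\Phi,
$$
with $\phi=0$ for $r<r_1$. Since $k<2$ outside $\NN$,
\begin{equation}\label{sup}
0\le\phi\le\Phi\le2(1+\eps)H\le1\qquad(r\ge r_1).
\end{equation}
Our barriers are
$$
w_\pm:=V_\pm\pm\phi\qquad\text{in }\OO_\pm:=G_\pm\setminus\NN.
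$$

In $\ZZ$ we have $|b|\le R+d\le2\eps^2r$. By \eqref{ab}, $\ZZ\subset\{t\le2s\}$, and in $\ZZ$
\begin{equation}\label{near}
|n|=1+O(\eps^2),\qquad\nabla U=(0,n)+O(\eps^2),\qquad \tilde b\cdot n=U+d+O\big(\eps^2(R+d)\big).
\end{equation}
Here and below, gradients are written in the coordinates $(a,b)$.

\begin{lemma}\label{phi}
For $\eps$ small and $r_1$ large, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Outside $\ZZ$ we have $\phi=o(1)r^{-3}$, $|\nabla\phi|=o(1)r^{-4}$ and $|\Delta\phi|=o(1)r^{-5}$.
\item In $\ZZ\setminus\NN$ we have $\Delta\phi\le o(1)r^{-5}$ and
$$
\nabla\phi=-\frac\phi R\Big((0,e)+O(\eps^2)\Big)+o(1)r^{-4},
$$
where the vector $e\in\R^3$ satisfies $|e|\le1$ and $n\cdot e=\alpha\mu+\eps(1-\mu^2)+O(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $\{r\ge r_1\}\setminus\NN$, where $d/2<R\le2r$. Regard
$$
\Phi=Hd^\alpha\big(|\tilde b|^{-\alpha}-\eps|\tilde b|^{-\alpha-1}\,\tilde b\cdot n\big)
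$$
as a function of $\tilde b\in\R^3$ with coefficients depending on $z$. Up to order two, each derivative in $\tilde b$ costs a factor $C/R$, and each derivative of the coefficients costs a factor $C/r$. The first and second derivatives of $\tilde b-b=dn$ are $O(d/r)$ and $O(d/r^2)$. By the chain rule,
\begin{equation}\label{chain}
\nabla\Phi=(0,\nabla_{\tilde b}\Phi)+O\Big(\frac\Phi r\Big),\qquad \Delta\Phi=\Delta_{\tilde b}\Phi+O\Big(\frac{\Phi}{rR}\Big).
\end{equation}
In three variables we compute
$$
\nabla_{\tilde b}\Phi=-\frac\Phi R\,e,\qquad e:=\alpha\frac{\tilde b}R+\frac{\eps}{1-\eps\mu}\Big(n-\mu\frac{\tilde b}R\Big),
$$
and
$$
\Delta_{\tilde b}\Phi=-\frac{Hk^\alpha}{R^2}\Big(\alpha(1-\alpha)(1-\eps\mu)-2\eps\mu\Big)\le-\frac\eps2\,\frac{\Phi}{R^2}.
$$
The two terms of $e$ are orthogonal, so $|e|^2\le\alpha^2+4\eps^2\le1$. The formula for $n\cdot e$ in $\ZZ$ follows from \eqref{near}.

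The cut-off satisfies $r|\nabla\chi|+r^2|D^2\chi|\le C/\log r_1=o(1)$. Using \eqref{sup} and $\frac{2\chi}{rR}\le\frac{\chi^2}{R^2}+\frac1{r^2}$, we get
\begin{equation}\label{cut}
\nabla\phi=\chi^2\nabla\Phi+o(1)r^{-4},\qquad \Delta\phi=\chi^2\Delta\Phi+o(1)\Big(\frac{\phi}{R^2}+r^{-5}\Big).
\end{equation}
Outside $\ZZ$ we have $R>\eps^2r$ and $k=o(1)$, so \eqref{chain} and \eqref{cut} give (a). In $\ZZ$ we have $1/r\le\eps^2/R$. This gives the formula for $\nabla\phi$, and also
$$
\Delta\phi\le\Big(-\frac\eps2+C\eps^2+o(1)\Big)\frac{\phi}{R^2}+o(1)r^{-5}\le o(1)r^{-5}. \qedhere
$$
\end{proof}

\begin{lemma}\label{B124}
For $\eps$ small and $r_1$ large, $\OO_-=\Omega$, $\OO_+\supset\overline\Omega$, and the functions $w_\pm$ satisfy \ref{B1}, \ref{B2} and \ref{B4}.
\end{lemma}

\begin{proof}
On $\NN$, \eqref{near} gives $U\le-\frac d2+C\eps^2d<0$. So $\NN\cap\overline\Omega=\emptyset$, which proves the statements on $\OO_\pm$. Property \ref{B2} follows from \eqref{room} and Lemma \ref{phi}. Property \ref{B4} follows from Lemma \ref{W}(d), because $0\le\pm(w_\pm-W_\pm)\le2$.

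For $w_-$, property \ref{B1} follows from Lemma \ref{W}(a). For $w_+$, by the same lemma, it suffices to show that $\{w_+\ge0\}$ does not accumulate on $\NN$. For this sign $H\le\frac29d$. On $\NN$ we have $h\le C\eps^2H$ by Lemma \ref{V}(b), and so $V_+\le-\frac d2+C\eps^2d$. Outside $\NN$ we have $\phi\le\frac49(1+\eps)d$ by \eqref{sup}. As $\frac49<\frac12$, the upper limit of $w_+$ at every point of $\partial\NN$ is negative.
\end{proof}

\subsection{The free boundary inequality}

\begin{lemma}\label{lemB3}
For $\eps$ small and $r_1$ large, the functions $w_\pm$ satisfy \eqref{B3'}.
\end{lemma}

\begin{proof}
Let $z$ be a zero of $w_\pm$. If $r\le R_0$, then $w_\pm=V_\pm$ near $z$. Lemma \ref{V}(a) and \eqref{qs} give $\GG[w_\pm]\ge c$ and $q_\delta\le C\delta$, which is enough.

Assume from now on that $r\ge R_0$. Lemma \ref{V}(c) applies with $\varphi=\phi(z)$. Thus
$$
\ell:=\mp U=h+\phi\ge cr^{-3},\qquad |P|=4\sqrt3\,s\,\ell\ge cr^{-2},
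$$
and
\begin{equation}\label{G0}
\GG[w_\pm]\ge cr^{-4}-C\frac\phi r-2\nabla V_\pm\cdot\nabla\phi\mp|\nabla\phi|^2 .
\end{equation}
By \eqref{qs} and the choice of $\delta_0$,
\begin{equation}\label{smallq}
q_\delta\le C\delta r^4=o(1)r^{-4}\qquad\text{if }r\le r_1^2 .
\end{equation}

\noindent\textbf{Case I: $z\notin\ZZ$.} By \eqref{G0} and Lemma \ref{phi}(a), $\GG[w_\pm]\ge cr^{-4}$. If $r\le r_1^2$, we conclude by \eqref{smallq}. Otherwise $|\eta|=2|b|\ge\eps^2r$ and $\ell\le Cr^{-3}$. Then \eqref{qs} gives $q_\delta\le C\delta\eps^{-4}r^{-4}=o(1)r^{-4}$, and we conclude again.

\medskip
\noindent\textbf{Case II: $z\in\ZZ$.} By \eqref{near} and $d<2R$,
\begin{equation}\label{mu}
\mu=\frac{d\mp\ell}{R}+O(\eps^2).
\end{equation}
For the upper sign, \eqref{sup} and $h\le C\eps^2H$ give $\phi\le\ell\le d/2\le R$. So $d\mp\ell>0$ for both signs. Since $\mu^2\le|\mu|$, Lemma \ref{phi}(b) gives
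$$
n\cdot e\ge(1-5\eps)\frac{d\mp\ell}{R}+\eps-C\eps^2 .
$$
We insert this in \eqref{G0}. We also use $\nabla V_\pm=(0,n)+O(\eps^2)$, $1/r\le\eps^2/R$ and $|e|\le1$, and for the lower sign we discard the term $|\nabla\phi|^2$. The result is
\begin{equation}\label{G1'}
\GG[w_\pm]\ge cr^{-4}+\eps\,\frac\phi R+\BB\,\frac{\phi}{R^2},\qquad
\BB:=\begin{cases}2(1-5\eps)\,d&\text{for the sign }-,\\[2pt] 2(1-5\eps)(d-\ell)-\phi&\text{for the sign }+.\end{cases}
\end{equation}
In both cases $0<\BB\le2d$. If $r\le r_1^2$, we conclude by \eqref{smallq}.

Let then $r\ge r_1^2$, so that $\phi=\Phi$. By \eqref{ab}, $|P|=2\sqrt3\,r\ell\,(1+O(\eps^2))$ and $|\xi|^2=3r^2(1+O(\eps^2))$. Therefore
\begin{equation}\label{qnear}
q_\delta=\big(1+O(\eps^2)\big)\frac{4d_0\ell}{\DD},\qquad \DD:=d_0^2+|b|^2+2d_0\ell .
\end{equation}
From $b=\tilde b-dn$ and \eqref{mu},
\begin{equation}\label{b2}
|b|^2=R^2-d^2\pm2d\ell+O(\eps^2R^2).
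\end{equation}

\medskip
\noindent\textbf{Claim:} $\ \BB\,\DD\ge\big(\frac54-C\eps\big)\,d_0R^2$.

\medskip
For the lower sign, $d=d_0$ and $\DD=R^2(1+O(\eps^2))$ by \eqref{b2}, so the claim is clear. Consider the upper sign, and put $j:=d_0/d\in(0,1)$, so that $H=\frac29(1-j)d$. Since $|k^\alpha-k|\le C\eps$ for $k\in[0,2]$,
$$
\phi=H\big(k+O(\eps)\big),\qquad \ell=H\big(k+O(\eps)\big).
$$
As $\mu\le1$, \eqref{mu} gives $k(1-\frac29k)\le1+C\eps$, that is, $\frac29(k-\frac32)(3-k)\le C\eps$. Because $k<2$, it follows that $k\le\frac32+C\eps$. Hence
$$
\BB=2d-3Hk+O(\eps d)\ge(1+j-C\eps)\,d .
$$
Next we use \eqref{b2} and the inequality $k^2(\frac92-2k)\le\frac{27}8$, valid for all $k\ge0$:
$$
\frac{\DD}{R^2}=1-\frac{(d+d_0)(\frac92H-2\ell)}{R^2}+O(\eps^2)
=1-\frac29(1-j^2)\,k^2\Big(\frac92-2k\Big)+O(\eps)\ge\frac{1+3j^2}{4}-C\eps .
$$
The main terms of these two bounds are at least $d$ and $\frac14$, so
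$$
\frac{\BB\,\DD}{R^2}\ge(1-C\eps)\,\frac{(1+j)(1+3j^2)}{4}\,d .
$$
It remains to check that $(1+j)(1+3j^2)\ge5j$. The difference equals
$$
(1-j)(1-3j)+3j^3=(1-2j)^2+j^2(3j-1).
$$
The left side is nonnegative for $j\le\frac13$, and the right side for $j\ge\frac13$. This proves the claim.

\medskip
Since $4\cdot\frac3{10}<\frac54$, the claim and \eqref{qnear} give, for small $\eps$,
$$
\frac3{10}\,q_\delta\le\BB\,\frac{\ell}{R^2}=\BB\,\frac{\phi}{R^2}+\BB\,\frac{h}{R^2}.
$$
Finally, $\BB h/R^2\le2kh/R\le C\eps^2Hk/R\le C\eps^2\phi/R\le\eps\,\phi/R$. Comparing with \eqref{G1'}, we obtain \eqref{B3'}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{B124} and \ref{lemB3}, the functions $w_\pm$ form a pair of barriers for every $\delta\le\delta_0$. Lemma \ref{slide} applies.
\end{proof}

\section{Proof of Theorem \ref{three}}\label{dim3}

The argument is a two-phase version of the classical use of the Hopf differential on a disc, as in Nitsche \cite{N85}.

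\begin{proof}[Proof of Theorem \ref{three}]
Whenever we work with a single phase, we make an orientation preserving linear change of variables that turns its matrix into the identity.

\medskip
\noindent\textbf{Step 1: each phase is a cone over a disc.} Suppose that a phase has two components on $\mathbb S^2$. The restrictions of $u$ to them, extended by zero, have Rayleigh quotient $2$. A nontrivial combination of the two has mean zero and the same quotient. Since $2$ is the first nonzero eigenvalue of $\mathbb S^2$, this combination is a linear function. But it vanishes on the other phase, which is open, and this is impossible. So both phases are connected, and $\{u=0\}$ is the cone over a single analytic Jordan curve $\gamma$.

We parametrize $\gamma$ so that $\{u>0\}$ lies to its left. Along $\gamma$ we set
$$
\varkappa:=\det(\gamma,\gamma',\gamma''),\qquad \psi:=\langle A_+\nabla u^+,\nabla u^+\rangle'=\langle A_-\nabla u^-,\nabla u^-\rangle' .
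$$
The last equality comes from \eqref{fbc}.

\medskip
\noindent\textbf{Step 2: two holomorphic functions.} Fix a phase, and let $f$ be the restriction of $u^\pm$ to its spherical disc. The tangential part of $D^2u^\pm$ is $\nabla^2f+f\,g_{\mathbb S^2}$, which is a trace-free Codazzi tensor. Parametrize the disc conformally by $\{|\zeta|<1\}$, preserving orientation. Then
$$
F_\pm(\zeta):=\zeta^2\,D^2u^\pm(\partial_\zeta,\partial_\zeta)
$$
is holomorphic and vanishes at $\zeta=0$. It extends across the unit circle, because $\gamma$ is analytic.

On the boundary, let $\mathbf t$ be the positively oriented unit tangent and $\nu$ the inner normal. By Hopf's lemma, $\nabla u^\pm=m\nu$ with $m>0$. Differentiating along $\mathbf t$ gives $u^\pm_{\mathbf t\nu}=\partial_{\mathbf t}m$ and $u^\pm_{\nu\nu}=-u^\pm_{\mathbf{tt}}=m\kappa_g$, where $\kappa_g$ is the geodesic curvature towards $\nu$. As $\zeta\partial_\zeta$ is a real multiple of $\nu+i\mathbf t$, we find that $F_\pm$ is a positive multiple of $m\kappa_g+i\,\partial_{\mathbf t}m$.

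Now $\kappa_g$ is a positive multiple of $\pm\varkappa$. Since $m^2=\langle A_\pm\nabla u^\pm,\nabla u^\pm\rangle$ is homogeneous of degree zero, $\partial_{\mathbf t}m$ is a positive multiple of $\pm\psi$. Therefore, along $\gamma$,
\begin{equation}\label{Fpm}
F_+=c_1\varkappa+ic_2\psi,\qquad F_-=-(c_3\varkappa+ic_4\psi),
\end{equation}
with positive continuous functions $c_1,\dots,c_4$.

\medskip
\noindent\textbf{Step 3: counting zeros.} Suppose that $\varkappa\not\equiv0$. Then $F_\pm\not\equiv0$. By \eqref{Fpm}, away from the finitely many common zeros on $\gamma$, the quotient $-F_+/F_-$ is bounded and its real part is bounded below by a positive constant. It therefore extends analytically along $\gamma$, and the total change of its argument is zero.

On the other hand, let $F_\pm$ have $n_\pm\ge2$ zeros inside the disc and $l_\pm$ zeros on the circle, counted with multiplicity. By the argument principle, the integral of $d\arg F_\pm$ over the positively oriented circle, with these zeros removed, is $2\pi n_\pm+\pi l_\pm$. The curve $\gamma$ is positively oriented for one disc and negatively for the other. So the argument of $F_+/F_-$ changes by at least $8\pi$, a contradiction. Hence $\varkappa\equiv0$, and $\gamma$ is a great circle.
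\end{proof}

\section{Proof of the main result (Theorem \ref{main})}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_0:=\max(3,4/\delta_0)$ and $K\ge K_0$. Let $T_\pm$ and $\delta\le\delta_0$ be given by Lemma \ref{twist}. By parts (a) and (b) of that lemma and by \eqref{gradU}, each phase of $u$ solves its equation, and $\langle A_\pm\nabla u^\pm,\nabla u^\pm\rangle=m_\pm^2$ on $\{p=0\}\setminus\{0\}$. The form $p$ has signature $(3,3)$. So $u$ is a singular two-phase cone.

For $f\ge0$ put
$$
J_\pm(f):=\int_D\langle A_\pm\nabla f,\nabla f\rangle+m_\pm^2\chi_{\{f>0\}}.
$$
Let $v-u\in H^1_0(D)$. Then $v^\pm-u^\pm\in H^1_0(D)$. Because $m_+^2-m_-^2=\Lambda$,
$$
J(v;D)=J_+(v^+)+J_-(v^-)+m_-^2\,|D\cap\{v=0\}|+(\lambda_--m_-^2)|D|.
$$
Write $q:=q_1\circ T_+$ and $q^*:=q_\delta\circ T_+$. We apply Proposition \ref{key} to $m_\pm^{-1}\,v^\pm\circ T_\pm^{-1}$ and change variables. By Lemma \ref{twist},
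\begin{align*}
J_+(v^+)-J_+(u^+)&\ge m_+^2\int_{E_+}\Big(\frac3{10}\,q^*-\frac4{15}\,q\Big),& E_+&:=D\cap\big(\{v>0\}\triangle\{u>0\}\big),\\
J_-(v^-)-J_-(u^-)&\ge m_-^2\int_{E_-}\Big(\frac3{10}\,q-\frac4{15}\,q^*\Big),& E_-&:=D\cap\big(\{v<0\}\triangle\{u<0\}\big).
\end{align*}
We add these two inequalities and the term $m_-^2|D\cap\{v=0\}|$, and we look at the resulting integrand. Recall that $u\ne0$ a.e. Set
$$
c_*:=\frac3{10}m_-^2-\frac4{15}m_+^2=\frac{m_-^2-8\Lambda}{30}>0 .
$$
\begin{itemize}
\item A point where $uv>0$ lies in neither of the sets $E_\pm$, and the integrand is zero.
\item A point where $uv<0$ lies in both. The integrand is $c_*q+\big(\frac3{10}m_+^2-\frac4{15}m_-^2\big)q^*\ge c_*q$.
\item A point where $v=0\neq u$ lies in exactly one. Since $q,q^*\in[0,1]$, the integrand is at least $m_-^2-\frac4{15}m_+^2\ge c_*q$.
\end{itemize}
Consequently
$$
J(v;D)-J(u;D)\ge c_*\int_{D\cap\{uv\le0\}}q .
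$$
By \eqref{qs}, $q_1\ge|P|/(3r^2)$. Together with Lemma \ref{twist}(b), this proves \eqref{quant}. In particular $u$ is an absolute minimizer.

If $J(v;D)=J(u;D)$, then $uv>0$ a.e.\ in $D$ by \eqref{quant}. So $u$, $v$ and $\frac12(u+v)$ have the same phases. Among functions with given phases, $J$ is strictly convex in the gradient. The minimality of $u$ then forces $\nabla v=\nabla u$, and hence $v=u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cyl}]
Take the matrices $A_\pm\oplus I_{N-6}$, and extend $u$ to be independent of the last $N-6$ variables. Given a competitor in $B_1$, discard its derivatives in these variables, apply Theorem \ref{main} on almost every six-dimensional slice, and integrate. The singular set of the free boundary is $(\{0\}\times\R^{N-6})\cap B_1$.
\end{proof}

\end{document}
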